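\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\renewcommand{\H}{\mathbf H}
\newcommand{\I}{\mathbf I}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\fS}{\mathfrak S}
\newcommand{\covol}{\operatorname{covol}}

\begin{document}

\title{On random $0/1$ matrices: the probability of a given determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find an asymptotic formula for the probability that a random $n\times n$
matrix of zeros and ones has determinant $m$, uniformly in the non-zero integer
$m$. In particular, the number of such matrices of determinant one is asymptotic
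to $e^{-3/4}\prod_{j\ge2}\zeta(j)^{-1}\cdot 2^{n^2+(n-1)/2}/\Gamma(\frac{n+1}2)$.
Equivalent statements hold for $\pm1$ matrices.
\end{abstract}

\maketitle

\section{Introduction}

Let $n$ be large, and let $B_n$ and $M_n$ be uniformly random $n\times n$
matrices with entries in $\{0,1\}$ and $\{-1,1\}$ respectively. Normalizing the
first row and column of $M_{n+1}$ shows that $\det M_{n+1}$ has the law of
$2^n\det B_n$, so the two models are interchangeable. Tao and Vu \cite{TV}
studied how large this determinant usually is and how often it vanishes. Both
problems are parts of a single one.

\medskip
\noindent{\bf Question.} Given an integer $m$, what is $\P(\det B_n=m)$?
\medskip

For $m=0$ the answer is now known. After work of Koml\'os \cite{Kom}, Kahn,
Koml\'os and Szemer\'edi \cite{KKS}, Tao and Vu \cite{TV} and others, Tikhomirov
\cite{Tik} obtained $(1/2+o(1))^n$. Recently Hu, Song and Wu \cite{HSW} proved
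that $\P(\det M_n=0)=(2+o(1))n^22^{-n}$.

Let us turn to $m\neq0$. The natural scale is
$$D_n:=2^{-n}\sqrt{n!}.$$
It was shown in \cite{TV} that usually
$|\det B_n|=D_n\exp(O(\sqrt{n\log n}))$, and Nguyen and Vu \cite{NV} proved a
central limit theorem for $\log|\det B_n|$. Divisibility properties were studied
by Nguyen and Wood \cite{NW}, among others. These results say little about an
individual value. Vu \cite{Vu} conjectured that each non-zero value has
probability at most $n^{-(1/2+o(1))n}$, while the bounds we know of in the
literature are exponential. In the other direction, Shah \cite{Sh} showed that
all values up to $c2^n/n$ occur. For matrices of fixed size with large entries,
the corresponding counting problem was solved by Duke, Rudnick and Sarnak
\cite{DRS}.

Define the singular series
$$\fS(m):=\prod_{j\ge2}\zeta(j)^{-1}\prod_{p^e\|m}\prod_{i=1}^e(1-p^{-i})^{-1}.$$
Our first result is an explicit formula.

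\begin{theorem}\label{explicit}
There is a constant $C$ such that, uniformly for $1\le|m|\le D_n/n^C$,
$$\P(\det B_n=m)=(1+o(1))\,\fS(m)\,e^{-3/4}\,
\frac{2^{(n-1)/2}}{\Gamma(\frac{n+1}2)}.$$
\end{theorem}

The case $m=1$ counts the $0/1$ matrices in $SL_n(\Z)$. The theorem comes from a
local limit theorem which holds at every non-zero integer. Write
$\gamma_\sigma(y)=\sigma^{-1}e^{-\pi y^2/\sigma^2}$, and let
$$\rho_n(m):=\E\,\gamma_{\sigma_0}(\det B_n-m),\qquad \sigma_0:=D_ne^{-\log^2n}.$$
This singular integral is the density of the determinant, averaged over a window
of $D_n^{1-o(1)}$ integers.

\begin{theorem}\label{main}
For each fixed $A$, uniformly in $m\ne0$,
$$\P(\det B_n=m)=(1+o(1))\,\fS(m)\rho_n(m)+O(n^{-A}/D_n).$$
\end{theorem}

The event $\det B_n=m$ is far less likely than $2^{-n}$, so we cannot discard the
usual exponentially rare bad events. Instead we condition on it. The main step,
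Proposition \ref{entropy}, shows that under any such conditioning the integer
kernel of the first $n-r$ rows has nearly maximal entropy on a large set of
coordinates. This lets us replace the last rows by wide random integer vectors,
at a cost $e^{o(n)}$. Kloosterman sums absorb the cost on the minor arcs, and the
major arcs are treated directly.

Several tools are borrowed. Row-by-row exposure, and the comparison with lazy
vectors through Hal\'asz's method \cite{Hal}, are as in \cite{KKS,TV}. The net
argument is that of Rudelson and Vershynin \cite{RV}. The entropy inequalities
for sums and dilates, including the Balog--Szemer\'edi--Gowers step, follow
\cite{Tao,GGMT}. Lemma \ref{BL} adapts the heat flow proof of the
Brascamp--Lieb inequality \cite{CC}.

Sections \ref{prelim} and \ref{height} collect estimates for lattices and random
subspaces. Section \ref{biased} states the entropy bound and draws its
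consequences, and Section \ref{pfmain} proves Theorem \ref{main}. The statements
used there are proved in Sections \ref{pfentropy}--\ref{integral}, the last of
which also proves Theorem \ref{explicit}.

\section{Lattices and deterministic counting}\label{prelim}

We write $\ell=\log n$, $D=D_n$ and $e(x)=e^{2\pi ix}$. The letters $c,C$ denote
positive absolute constants, and harmless roundings are omitted. We write
$X\lesssim Y$ for $X\le\exp(O(n^{0.1}))Y$. Entropy, differential entropy and
mutual information are $\H$, $h$ and $\I$. The Euclidean norm is $|v|$, and
$\|v\|$ is the distance from $v$ to the integer lattice. A uniform $0/1$ vector
$x$ satisfies $|\E e(x\cdot v)|\le e^{-c\|v\|^2}$.

We use the following facts freely \cite{Cas,Ban}. A lattice of rank $j$ with
successive minima $\lambda_i$ has a basis with $|v_i|\le j\lambda_i$, which we
call \emph{reduced}. Its covolume is $j^{O(j)}\prod\lambda_i$. A ball of radius
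$s$ contains at most $(2j)^{O(j)}\prod\max(1,s/\lambda_i)$ of its points. The
minima of the dual satisfy $\lambda_i\lambda^*_{j+1-i}\le j$. Finally, $\Z^j$ has
$O(d^{j-1}\log2d)$ sublattices of index $d$.

The \emph{height} $N$ of a set of independent integer rows is the covolume of
their integer kernel. The volume they span is $gN$, where their \emph{index} $g$
is the gcd of their maximal minors.

We take three estimates from \cite[Sections 2 and 8]{TV}. A subspace of
codimension $j$, over any field, contains $x$ with probability at most $2^{-j}$.
Over $\R$ the same holds for its $1/(3\sqrt n)$-neighbourhood. For $j\ge4$, the
distance from a random sign vector to the subspace differs from $\sqrt j$ by more
than $s+2$ with probability at most $4e^{-s^2/16}$.

\begin{lemma}[{\cite[Theorem 4.3]{RV}}]\label{LCD}
Let $1\le j\le ct$. With probability $1-e^{-ct}$, every real vector $v$ in the
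kernel of a random $(t-j)\times t$ sign or $0/1$ matrix with $|v|\le e^{ct/j}$
satisfies $\|v\|\ge c\min(|v|,\sqrt t)-1$.
\end{lemma}

The $0/1$ case follows from the sign case by appending the coordinate
$-\sum v_i$. We call such a kernel \emph{unstructured}.

\begin{lemma}\label{pack}
Let $r\le n^{0.01}$, $T_1\ge\dots\ge T_r\ge1$ and $\cN=\prod T_i\le e^{n^2}$. Let
$w$ be an integer $s\times r$ matrix whose rows are independent and span volume at
most $\Omega$. For any $b$ and any $m\neq0$, the number of integer $r\times r$
matrices $Z$ with $|Z_{ij}|\le T_j$, $wZ=b$ and $\det Z=m$ is
$$\lesssim(\Omega\cN)^{r-s}/(T_{s+1}\cdots T_r).$$
\end{lemma}

\begin{proof}
First let $s=0$ and $\Omega=1$. Let $U$ be the set of real matrices within
$1/(10r)$ of the identity in each entry. The sets $UZ$ have volume
$\gtrsim|m|^r$, and they are disjoint for distinct $Z$ with the same row lattice.
They lie in the region $|Z_{ij}|\le2T_j$, $|\det Z|\le2|m|$. This region has
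volume $\lesssim|m|\cN^{r-1}$, because a Gaussian determinant has bounded density.
There are $\lesssim|m|^{r-1}$ row lattices, and the claim follows.

In general, choose $r-s$ rows of $Z$ which together with $b$ determine $Z$.
Rescale $\R^r$ so that the box becomes a unit cube. Let $\mathcal B$ be the lattice
of integer points in the row space of $b$, which we may assume has rank $s$.
Then $\covol\mathcal B\ge1/(T_1\cdots T_s)$. A reduced basis for the rows of $w$
shows that the minima of $\mathcal B$ satisfy $\prod\max(1,\lambda_i)\lesssim\Omega$.

The lattice $\Z^r/\mathcal B$ has covolume $1/N'$, where $N'=\cN\covol\mathcal B$.
In it the chosen rows have a prescribed non-zero determinant, so the first case
leaves $\lesssim N'^{\,r-s-1}$ choices for their images. Each row has
$\lesssim\Omega/\covol\mathcal B$ lifts to the box. The total is
$\lesssim(\Omega\cN)^{r-s}/N'$.
\end{proof}

\section{The height of a random subspace}\label{height}

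The next lemma fails with super-exponentially small probability, so it survives
conditioning on the determinant.

\begin{lemma}\label{heights}
Let $n^{10^{-5}}\le z\le n^{0.01}$. With probability $1-e^{-n\ell^2}$ the matrix
$B_n$ has the following properties.
\begin{enumerate}
\item[(a)] Every $t\times t$ minor is at most $D_te^{n^{0.86}}$ in absolute value.
\item[(b)] Some $n-n^{0.8}$ rows have height at least $De^{-n^{0.87}}$, and some
$n-z$ rows have height at least $De^{-n\ell^7/z}$.
\item[(c)] For $n^{0.8}\le j\le n/\ell^3$, the integer kernel of the first $n-j$
rows has at most $\ell^3$ independent vectors shorter than $e^{cn/j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Pass to a sign matrix and multiply the successive distances. In codimension
at least $n^{0.8}$, a relative deviation of $n^{-0.2}$ has probability
$e^{-cn^{0.4}}$. More than $n^{0.65}$ such deviations have probability at most
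$2^ne^{-cn^{1.05}}$. Now sum over the minors.

For the rest we use a dilation trick. Let $J=\lceil3\log_2n\rceil$. If
$x_0,\dots,x_{J-1}$ are uniform $0/1$ vectors, then $\sum2^ix_i$ is uniform on a
cube of side $2^J$. Comparing volumes of fundamental cells, this sum takes each
value in the cokernel $G$ of a non-singular $0/1$ matrix with probability at most
$2/|G|$. Similarly, its projection to the kernel of a set of rows of height $N$
takes each value with probability at most $1/N$. Taking $J$th roots gives bounds
for a single $x_i$.

\emph{Short kernel vectors.} Let $I$ be a set of $n-j$ rows of height at least
$e^{0.4n\ell}$, with $j\le n/\ell^2$. By Hadamard's inequality its index is at
most $e^{0.1n\ell}$. The cokernel $G$ of a largest minor has order at least
$e^{0.39n\ell}$, and it has a subgroup of index at most $e^{0.1n\ell}$ generated by
$j$ elements. Condition on a minor with these two properties.

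Put $a=\ell^3$. If there are $a$ independent kernel vectors shorter than
$e^{n/(100j)}$, they give $a$ independent relations among the classes of the other
$j$ columns in $G$. An invertible $a\times a$ block of these relations acts on
$G^a$ with kernel of size at most $e^{0.11n\ell a}$. By dilation, given relations
hold with probability at most $e^{-0.06na}$. There are at most $4^ne^{0.02na}$
choices of minor and relations. So we may assume that no such $I$ has $a$
independent kernel vectors this short.

\emph{Adding a row.} Let $\cL$ be the projection of $\Z^n$ to the kernel of a set
$I$ of $n-j$ independent rows. It is dual to the integer kernel, and its minima
are at most $1$. Adding a row with image $\bar x\in\cL$ multiplies the height by
$|\bar x|/\delta$, where $\delta$ is the largest integer with $\bar x\in\delta\cL$.

Let $j\ge n^{0.8}$. Each prime divides $\delta$ with probability at most
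$2^{-j}$. A prime larger than $e^{Cn\ell/j}$ can do so only if $\bar x$ lies in the
span of the vectors of $\cL$ shorter than $\sqrt ne^{-Cn\ell/j}$, and this span has
dimension at most $j/2$. Thus the multiplier is at least $1$ except with
probability $e^{-cj}$. It is at least $(1-n^{-0.2})\sqrt j/2$ except with
probability $e^{-cn^{0.4}}$.

Now let $z\le j\le n/\ell^2$, and let $I$ have height $N\ge e^{0.4n\ell}$. All but
$\ell^3$ minima of $\cL$ are at most $e^{-cn/j}$. Counting lattice points and
using dilation, we get for $s\ge C\ell$ that
$$\P(|\bar x|\le e^{-s})\quad\text{and}\quad\P(\bar x\in b\cL)\ \ (b\ge e^s)$$
are at most $\exp(-c\min(js,n)/\ell)$. We sum this over $b\le e^{n/\ell^2}$. A
larger $\delta$ forces $\bar x$ into a fixed subspace of dimension $O(\ell^3)$,
which in the same way has probability at most $e^{-cn/\ell}$.

Put $s_j=\max(C\ell,n\ell^5/(zj))$. In all these cases the multiplier is below
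$e^{-2s_j}$ with probability at most $e^{-cn\ell^4/z}$.

\emph{Conclusion.} Go through the rows in order, rejecting a row if its multiplier
is below $e^{-2s_j}$, until $n-z$ rows are accepted. Outside probability
$2^ne^{-cn\ell^4}$, fewer than $z$ rows are rejected, and at most $n^{0.65}$ rows
with $j\ge n^{0.8}$ miss the bound $(1-n^{-0.2})\sqrt j/2$. Multiplying the bounds
shows that the height hypothesis holds whenever it is needed, and proves (b).
Part (c) follows by considering the accepted rows among the first $n-j$.
\end{proof}

\section{The kernel of a biased matrix}\label{biased}

Let $1\le r\le n^{0.01}$. A law on $(n-r)\times n$ zero-one matrices of full rank
is \emph{admissible} if it is invariant under permutations of rows and of columns,
and has density at most $e^{2n\ell}$ with respect to the uniform law.

Let $N$ be the height of such a matrix. Let the columns of the $n\times r$ matrix
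$V$ be a uniformly chosen reduced basis of its integer kernel, and let
$T_1\ge\dots\ge T_r$ be their lengths, rounded up to powers of two. Put
$\cN=\prod T_i$, so that $N\le\cN\lesssim N$.

\begin{proposition}\label{entropy}
Let $n^{0.99}\le k\le n/\ell^{30}$. Under an admissible law, the first $k$ rows of
$V$ have entropy at least $k(\E\log N-d)$, where $d=\ell^{O(1)}k^2/n$. There is a
permutation-invariant set $\mathcal G$, of uniform measure at least $1-e^{-cn}$,
such that for admissible laws supported on $\mathcal G$ one may take $d=n^{0.91}$.
\end{proposition}

We prove this in Section \ref{pfentropy}. In Theorem \ref{main} we may assume
$1\le|m|\le n^n$. Set
$$\nu=n^{10^{-4}},\qquad R=e^{n/\nu^3},\qquad\sigma=D/R^{10},\qquad
K(y)=\gamma_\sigma(y-m),$$
$$W(y)=1_{|y|=|m|}+\fS(m)\,(K(y)+K(-y))\,1_{y\neq0}.$$
Inside expectations, these functions are evaluated at $\det B_n$. Until further
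notice we assume
\begin{equation}\label{mass}
\E W\ge e^{-\sqrt n}/D .
\end{equation}
Let $\P^*$ have density $W/\E W$. Under $\P^*$ the matrix $B=B_n$ is non-singular,
and its first $n-r$ rows have an admissible law. Call these rows \emph{good} if
their volume is at most $De^{n^{0.9}}$ and
$$T_{l+1}\cdots T_r\ge D^{1-l/r}e^{-S}\quad(0\le l\le r),\qquad
S:=n\ell^{10}/\sqrt r.$$

\begin{lemma}\label{good}
For $\nu\le r\le\nu^{20}$, the first $n-r$ rows are good with $\P^*$-probability
$1-o(1)$.
\end{lemma}

\begin{proof}
The volume bound follows from Lemma \ref{heights}(a). Let $z=\sqrt r$, and let
$J$ be the set of the last $r$ rows. Choose uniformly a set $E'$ of $z$ columns
whose complement has the height given by Lemma \ref{heights}(b), allowing all
sets if there is none. Let $V'$ be a random reduced basis for the left kernel of
the other columns.

Apply Proposition \ref{entropy} to the transpose, with $k=n^{0.99}$. By
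exchangeability and subadditivity, the rows of $V'$ indexed by $J$ have entropy at
least $r(\log D-2n\ell^7/z)$. Given the column span $\mathcal V$ of this
$r\times z$ matrix, each column is determined by at most $z$ coordinates. Hence
\begin{equation}\label{lowerV}
\H(\mathcal V)\ge(r-2z)\log D-2rn\ell^7/z .
\end{equation}

Next choose $z$ rows $E$ outside $J$ such that the rows outside $J\cup E$ have
height $N_0\gtrsim De^{-n\ell^7/z}$. This is possible by Lemma \ref{heights}(b),
since deleting a row divides the height by at most $\sqrt n$. Let $\mathcal K$ be
their integer kernel, of rank $\bar r=r+z$, and let $P_l$ be the product of its
$\bar r-l$ smallest minima. Let $l$ maximize
$$s:=(1-l/\bar r)\log N_0-\log P_l .$$
Taking $l=0$ shows $s\ge-O(r\ell)$.

Let $\mathcal U$ be the span of the vectors $((Bv)_{J\cup E},v_{E'})$,
$v\in\mathcal K$. The projection of $\mathcal U^\perp$ to the coordinates $J$ is
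$\mathcal V$. To specify $\mathcal U$, first list the images of the $\bar r-l$
shortest basis vectors; there are $\lesssim P_l^{\bar r+z}$ choices. Then list
the other $l$ images modulo the span of these; there are
$\lesssim(N_0/P_l)^{z+l}P_l^l$ choices. Specifying $l$ and the dyadic sizes of the
minima costs $O(r\ell)$ in entropy. Thus
$$\H(\mathcal V)\le\E\big((\bar r+z)\log N_0-\bar rs\big)+O(n^{0.1}).$$
With \eqref{lowerV} this gives $\E s\le n\ell^8/\sqrt r$. So
$s\le n\ell^9/\sqrt r$ with probability $1-o(1)$. The kernel of the first $n-r$
rows is a sublattice of $\mathcal K$, so its minima are at least the corresponding
minima of $\mathcal K$. This gives the claim.
\end{proof}

The next lemma replaces random rows by wide ones. Let $C_1$ and $C_2$ be the first
and second blocks of $k/2$ rows of $V$. Let $\cS$ consist of $C_2$, the $T_i$, and
any further data of entropy $O(rn\ell)$. Let $r'\le r$. Suppose $\cS$ determines
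an integer $r'\times r$ matrix $Y$ with $|Y_{il}|\le nT_l$, and a function
$0\le\Psi\le3$ on the integer $r'\times r$ matrices with $|Z_{il}|\le2nT_l$. For
$1\le j\le k/(10r)$ put
$$\mathsf M_0=\cN^{-r'}\sum_Z\Psi(Z),\qquad
\mathsf M_1=\max_{s,w,b}\cN^{s-r'}\sum_{wZ=b}\Psi(Z).$$
Here $1\le s\le8n\ell/k$, and $w$ has $s$ independent integer rows spanning volume
at most $n^{jr}$.

\begin{lemma}\label{wide}
Let $U$ be a uniform $r'\times(k/2)$ zero-one matrix. With probability $1-o(1)$,
$$\E_U\Psi(Y+UC_1)\lesssim
e^{\ell kd/j}\big(\mathsf M_0+2^{-k/4}\mathsf M_1+e^{-n\ell}\big).$$
\end{lemma}

\begin{proof}
Suppose first that the rows of $C_1$ are independent and uniform in
$\prod[-T_l,T_l]$. Expand the $j$th moment using copies $U_1,\dots,U_j$. Let
$r'-s_i$ be the increase in rank when $U_i$ is stacked below its predecessors.
Conditionally on those, $\P(s_i\ge s)\le2^{-sk/4}$.

Each value of the tuple $Z_i=Y+U_iC_1$ has probability at most
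$\prod\cN^{s_i-r'}$. Given the earlier ones, $Z_i$ satisfies a system $wZ_i=b$ of
rank $s_i$. Here $w$ comes from projecting the integer left kernel of the stack,
so it spans volume at most $n^{jr}$. Sum over $Z_j,\dots,Z_1$ in turn, using the
trivial bound when $s_i>8n\ell/k$, and then average over the $U_i$. The $j$th root
of the moment is $\lesssim\mathsf M_0+2^{-k/4}\mathsf M_1+e^{-n\ell}$. So the
asserted bound fails with probability at most $e^{-\ell kd}$.

By Proposition \ref{entropy}, the true law of $C_1$ given $\cS$ has average
relative entropy $O(kd)$ with respect to the uniform one. Under the true law the
failure probability is therefore $O(1/\ell)$.
\end{proof}

\begin{corollary}\label{rare}
Let $\nu\le r\le\nu^{20}$. An event which depends on the first $n-r$ rows and has
uniform probability at most $e^{-cn}$ has $\P^*$-probability $o(1)$.
\end{corollary}

\begin{proof}
If $Z$ is the product of the last $r$ rows with $V$, then
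$|\det B|=g_0|\det Z|$, where $g_0$ is the index of the first $n-r$ rows. Apply
Lemma \ref{wide} to the indicator of $g_0|\det Z|=|m|$, with $k=n/r^{0.8}$ and
$j=n/r^{2.2}$. Then $\ell kd/j\le\ell^{O(1)}n/r^{0.2}$. When the rows are good,
Lemma \ref{pack} gives
$\mathsf M_0,\mathsf M_1\le\exp(\ell^{O(1)}n/r^{0.2})/D$. Also $K\le R^{10}/D$.

Let $\overline W$ be the average of $W$ over the first $k/2$ entries of the last
$r$ rows. We have shown that $\overline W\le e^{o(n)}/D$ with $\P^*$-probability
$1-o(1)$. On this event the remaining entries have $\P^*$-density
$\overline W/\E W\le e^{o(n)}$, which proves the claim.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pfmain}

Let $\mathfrak c_q$ be the Ramanujan sum. We remove the major arcs from the
indicator of $m$ by setting
$$f(y)=1_{y=m}-K(y)\sum_{q\le R}\mathfrak c_q(y-m).$$
Note that $|f(y)|\le1_{y=m}+R^{12}/D$. A discrete Gaussian of width $T$ is an
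integer with law proportional to $\gamma_T$. We need three more lemmas, which are
proved in Sections \ref{kloos}--\ref{integral}.

\begin{lemma}\label{minor}
Let $D\le T^\nu\le DR^{O(1/\nu)}$, and let $g$ be an integer with
$1\le|g|\le R^{O(1/\nu)}$. Let $Z$ be a $\nu\times\nu$ matrix of independent
discrete Gaussians of width $T$. Then for every real matrix $\Xi$,
$$|\E f(g\det Z)e(\Xi\cdot Z)|\le R^{-0.05}/D.$$
\end{lemma}

\begin{lemma}\label{halasz}
Let $B'$ consist of the first $n-\nu$ rows of $B_n$, and let $g$ be its index.
There is an event $\mathcal H$, depending on $B'$ and of probability at least
$1-e^{-cn}$, with the following properties. On $\mathcal H$, if
$\theta\in(\R/\Z)^n$ is non-zero, has order at most $R$ and satisfies
$B'\theta=0$, then
\begin{equation}\label{far}
\|\theta+v\|\ge c\sqrt n\quad\text{for all real }v\in\ker B'\text{ with }
|v|\le R^{11}.
\end{equation}
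Moreover $\P(\mathcal H,\,g=a)=O(a^{-\nu})$ for $2\le a\le R$.
\end{lemma}

\begin{lemma}\label{arch}
For each fixed $A$ we have $\E K=\rho_n(m)+O(n^{-A}/D)$. For an event $\mathcal E$
depending on the first $n-1$ rows,
$\E K1_{\mathcal E}\le(n^C\P(\mathcal E)^{1/3}+e^{-cn})/D$.
\end{lemma}

Singular matrices contribute at most $e^{-cn}/D$ to $\E K$, by \cite{KKS}. So if
\eqref{mass} fails, Theorem \ref{main} follows from Lemma \ref{arch}. We continue
to assume \eqref{mass}.

\subsection*{Two groups of rows}
Take $r=\nu^{20}$, $k=n/\sqrt\nu$ and $j=n^{0.95}$. By Corollary \ref{rare},
$\P^*(\mathcal G)=1-o(1)$. Conditioning on $\mathcal G$, we may use Lemma
\ref{wide} with $\ell kd/j\le n^{0.97}$.

Multiply the last $r$ rows of $B$ by $V$. Call the first $r-\nu$ rows of the
result $X$, and the last $\nu$ rows $X'$. Then $\det B=g_0\det(X;X')$, where $g_0$
is the index of the first $n-r$ rows with a suitable sign. We resample the rows
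behind $X$ on the first block of $k/2$ columns, and the rows behind $X'$ on the
second block. Write $\E_{X'}$ for the second average. We put $g_0$ and the
contributions of the fixed entries to $X,X'$ into $\cS$.

With $\P^*$-probability $1-o(1)$ the first $n-r$ rows are good, and so
$$T_1,\ |g_0|,\ (\cN/D)^{\pm1}\le e^{n/\nu^9}.$$
With the same probability,
\begin{equation}\label{generic}
\begin{gathered}
\text{each resampled row of }X'\text{ lies in any given subspace}\\
\text{of dimension }2\nu\text{ with probability at most }e^{-ck}.
\end{gathered}
\end{equation}
To see this, note that the kernel is unstructured, by Corollary \ref{rare}. The
columns are exchangeable, so Hoeffding's inequality and a net show that every
kernel vector with $\sqrt n\le|v|\le e^{c'k/r}$ has $\|v\|\ge c\sqrt k$ on the
second block. Now average $\E e(x\cdot v)$ over the ball of radius $e^{c'k/r}$
among the kernel vectors annihilating the subspace. This ball has dimension at
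least $r/2$, and \eqref{generic} follows.

Suppose $X$ has full rank. Give its integer kernel $\mathcal C\subset\Z^r$ the norm
$(\sum T_i^2z_i^2)^{1/2}$, and let $\mu_1\le\dots\le\mu_\nu$ be its minima and $v$
its covolume. If $C$ is a basis of $\mathcal C$, then $\det(X;X')=g'\det(X'C)$ for
an integer $g'$ with $0<|g'|\lesssim\cN/v$. Put $L=e^{n/\nu^6}$. Call $X$
\emph{large} if it has full rank and $\mu_1\ge T_1$. Call it \emph{round} if in
addition $v\ge\cN/L$ and $\mu_\nu\le L\mu_1$. We apply Lemma \ref{wide} to
$$\Psi_1(X)=1_{\text{large, not round}}\,\E_{X'}W,\qquad
\Psi_2(X)=1_{\text{round}}\,|\E_{X'}f|.$$
For both functions $\mathsf M_1\le e^{o(k)}/D$. This follows from Lemma \ref{pack},
with the $\nu$ rows of $X'$ treated as further constraints.

\subsection*{The minor arcs}
To bound $\mathsf M_0$, fix the $\mu_l$ up to factors of two; there are
$\lesssim1$ cases. A given $\mathcal C$ arises from a proportion
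$\lesssim v^{\nu-r}$ of the matrices $X$. It has $\gtrsim\mu_\nu/\mu_1$ bases with
lengths $O(\nu\mu_l)$. Let $C$ now be a random $r\times\nu$ matrix whose entries
are independent discrete Gaussians of widths $r\mu_l/T_i$. For large $X$, each of
these bases has probability $\gtrsim\cN^\nu/v^r$. So the mean over such $X$ of a
function $G(g',C)\ge0$ is
\begin{equation}\label{unfold}
\lesssim\Big(\frac v\cN\Big)^\nu\frac{\mu_1}{\mu_\nu}
\sum_{0<|g'|\lesssim\cN/v}\E_C\,G(g',C).
\end{equation}

If $X'$ has full rank, column $l$ of $X'C$ has size $n^{O(1)}\mu_l$, apart from
Gaussian tails of mass $e^{-n^2}$. It takes each value with probability at most
$(T_1/\mu_l)^\nu$. By Lemma \ref{pack}, each non-zero value of $\det X'C$ has
probability $\lesssim T_1^{\nu^2}/v$. Since $\sum_yW(y)\lesssim1$, the bound
\eqref{unfold} gives
$$\mathsf M_0(\Psi_1)\le L^{-1/2}/D.$$

For round $X$ we have $\mu_l=D^{1/\nu}L^{O(1)}$, and $g=g_0g'$ satisfies
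$|g|\le L^2$. Let $X''$ be an independent resampling of $X'$. Then
$$\E_C|\E_{X'}f|^2=\E_{X',X''}\E_C\,f(g\det X'C)f(g\det X''C).$$
Let $T=D^{1/\nu}L^{C_0}$ with $C_0$ a large constant, and let $2\nu-s$ be the rank
of the stack $(X';X'')$. All minors of the stack are $L^{o(1)}$.

Suppose $s=0$. The integer kernel of the stack has a basis shorter than $L$. By
Poisson summation, each column of $(X'C;X''C)$ has a Gaussian law on a sublattice
of $\Z^{2\nu}$ of index at most $L$, up to relative error $e^{-n^2}$. Its widths lie
between $TL^{-O(1)}$ and $T/2$. Dividing this law by $\gamma_T^{\otimes2\nu}$ gives a
positive definite function with value $L^{O(\nu)}$ at the origin. Such a function
is a mixture of characters of total mass $L^{O(\nu)}$. Lemma \ref{minor} therefore
bounds the inner expectation by $L^{O(\nu^2)}R^{-0.1}/D^2$.

Suppose $s\ge1$. Each value of $(X'C,X''C)$ has probability at most
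$L^{O(\nu^2)}T^{-\nu(2\nu-s)}$. Count the values of $X'C$, and then those of $X''C$
under its $s$ linear constraints, by Lemma \ref{pack}. (A rank-deficient $X'$ or
$X''$ gives determinant zero.) This bounds the inner expectation by
$R^{25}T^s/D^2$. By \eqref{generic}, this value of $s$ has probability at most
$4^\nu e^{-cks}$. As $\log T$ and $\log R$ are $o(k)$, these terms are negligible.

Since $L^{\nu^2}=R^{1/\nu}$, we conclude that $\mathsf M_0(\Psi_2)\le R^{-0.04}/D$.
Lemma \ref{wide} now gives an event $\mathcal A$, not depending on the resampled
entries, with $\P^*(\mathcal A)=1-o(1)$ and
\begin{equation}\label{psi}
\E\,1_{\mathcal A}(\Psi_1+\Psi_2)\le L^{-1/3}/D .
\end{equation}

\subsection*{The major arcs}
Let $\mathcal A'$ be the event that $B'$ has an unstructured kernel and volume at
most $De^{n^{0.9}}$, that $\mathcal H$ holds, and that \eqref{far} also holds on the
second block of columns with $c\sqrt k$ in place of $c\sqrt n$. Then
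$\P^*(\mathcal A')=1-o(1)$. This follows from Corollary \ref{rare} and, for the last
condition, from exchangeability and a net of size $R^{O(\nu)}$. On
$\mathcal A\cap\mathcal A'$ the matrix $X$ is large.

Let $\chi$ be the indicator of $\mathcal A\cap\mathcal A'\cap\{X\text{ is round}\}$.
It does not depend on the entries resampled in $X'$. By \eqref{psi} and
\eqref{mass},
\begin{equation}\label{chi}
\E W(1-\chi)=o(\E W),\qquad|\E f\chi|\le L^{-1/3}/D .
\end{equation}

Write $\det B=\pm g\det Z$, where $g$ is the index of $B'$ and $Z$ is the product of
the last $\nu$ rows with a basis of the integer kernel of $B'$. Expand $K$ as a
Fourier integral over frequencies $|\beta|\le n/\sigma$, with negligible error. As
a function of one of the last rows $x$, we have $\beta\det B=x\cdot v$ with
$v\in\ker B'$ and $|v|\le R^{11}$. By the block form of \eqref{far}, we may
therefore replace the rows of $Z$ modulo $q\le R$, one at a time, by independent
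uniform residues. The total error is $R^{O(\nu)}e^{-ck}/D$. Thus
$$\E\,\chi1_{\det B=m}=\E\,\chi K\fS_g+O(L^{-1/3}/D),\qquad
\fS_g:=\sum_{q\le R}\mathfrak c_q(m)\P(q\mid g\mathfrak g).$$
Here $\mathfrak g$ is the gcd of the maximal minors of a Haar random
$(\nu-1)\times\nu$ matrix over $\widehat\Z$.

Counting sublattices gives $\P(q\mid\mathfrak g)=O(q^{-2}\log2q)$. Hence
$|\fS_g|\le n^Cg^2$. By Lemmas \ref{halasz} and \ref{arch}, the terms with $g>1$
contribute $O(n^{-A}/D)$.

For $g=1$ we can complete the sum, because $|\mathfrak c_q(m)|\le(q,m)$ and
\begin{equation}\label{tail}
\sum_{q>R}\frac{(q,m)^{1/2}}{q^{1.2}}\le CR^{-0.1}\sum_{a\mid m}a^{-0.6}
\le R^{-0.1}e^{\sqrt n}.
\end{equation}
The complete sum is the density at $m$ of the determinant of a Haar matrix over
$\widehat\Z$. Counting row lattices, this equals
$$\prod_{i=2}^\nu\zeta(i)^{-1}\prod_{p^e\|m}\prod_{i=1}^e
\frac{1-p^{1-\nu-i}}{1-p^{-i}}=(1+o(1))\fS(m).$$
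Combining this with \eqref{chi}, we get
$$\P(\det B=m)=\fS(m)\E K+o\big(\P(\det B=m)+\fS(m)\E K\big)+O(n^{-A}/D).$$
Lemma \ref{arch} completes the proof. \qed

\section{Proof of Proposition \ref{entropy}}\label{pfentropy}

We follow a block of the inverse matrix as rows and columns are added. Each new
column supplies enough entropy to keep pace with the growth of the determinant.
Each new row recovers a part of whatever entropy is still missing.

\subsection*{Bordering the matrix}
Put $u=n^{0.6}$, $p=n^{0.7}$ and $\beta=n^{0.85}$. Place $u$ uniform $0/1$ rows
above the given matrix. Then place on its left $u$ columns with entries
$\lfloor n^{100}\xi\rfloor$, the $\xi$ being independent standard Gaussians. Let
$A_t$ be the leading $t\times t$ block, where $n/2\le t\le n-\beta$, and let
$q_t=|\det A_t|$.

\begin{lemma}\label{regular}
With probability $1-O(n^{-10})$, the matrices $A_t^{\pm1}$ have norm $n^{O(1)}$, we
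have $|\log(q_t/D_t)|\le n^{0.9}$, and the first $u$ unit vectors generate the
cokernels of both $A_t$ and $A_t^T$.
\end{lemma}

\begin{proof}
Let $A$ be the unbordered part of $A_t$, and let $a=n^{0.55}$. If $A$ has $a$
singular values below $n^{-3}$, then some $a$ rows are within $n^{-2}$ of the span
of the others. (Choose a largest minor of the singular vectors.) This has uniform
probability at most $2^{n-a^2}$. The same bound applies to corank at least $a$
modulo a prime, and only primes up to $n^n$ need be considered. So we may exclude
all these events.

By a net argument, the $u$ new rows are bounded below by $1/n$ on the unit sphere
of the small singular space. Thus the last $t-u$ columns have least singular value
at least $n^{-6}$. The first $u$ columns project to a rounded Gaussian matrix on
the orthogonal complement, which gives the norm bound. The estimate for $q_t$ then
follows from Lemma \ref{heights}(a),(b).

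Half of the new columns bring $A$ to full rank over $\mathbf Q$, and hence modulo
all but $n^2$ primes. Modulo each of these primes, every further column raises the
rank with probability at least $1/3$ until it is full. The same applies to rows,
and the last claim follows.
\end{proof}

All entropies below are $O(n^4)$, so we can ignore the exceptional event. We define
$\mathcal G$ by the following requirement, for all $t$ and all $k\le a\le2k$: after
a random permutation of rows and columns and bordering, columns $a+1,\dots,t$ of
$A_t$ have an unstructured left kernel with probability at least $1-n^{-10}$. Its
measure is as claimed, by Lemma \ref{LCD} and Markov's inequality.

Let $F$ be the leading $a\times b$ block of $A_t^{-1}$, where $a,b\ge u$, and put
$\H_t(a,b)=\H(F)$. The rows of $A_t^{-1}$, cut to their first $b$ coordinates,
generate a lattice $\cL\supset\Z^b$. By Lemma \ref{regular}, $F$ determines $\cL$,
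and $\cL/\Z^b$ is the cokernel of $A_t^T$. The same holds for columns. In
particular, a vector of polynomial size in either lattice has entropy $O(n\ell)$
given $F$.

Let
$$\eta=\H_t(a+1,b)-\H_t(a,b),\qquad\eta'=\H_t(a,b+1)-\H_t(a,b).$$
By exchangeability, $\eta$ decreases in $a$ and $\eta'$ decreases in $b$. Put
$$\delta=n^{0.9}+\eta(a,b)-\eta(a+2p,b)+\eta'(a,b)-\eta'(a,b+2p).$$
We shall average over $u+k\le a\le u+k+\beta$ and $u\le b\le u+\beta$. By
telescoping, the average of $\delta$ is $O(n^{0.9})$.

Let $x$ and $y$ be the row and column that border $A_t$ in $A_{t+1}$. Let $Y$ be
the first $b$ coordinates of $xA_t^{-1}$, and $Y'$ the first $a$ coordinates of
$A_t^{-1}y$. If $\pi$ is the Schur complement, $A_{t+1}^{-1}$ contains the block
$$\begin{pmatrix}F+Y'Y/\pi&-Y'/\pi\\-Y/\pi&1/\pi\end{pmatrix}.$$
This block determines $F,Y,Y'$, and its entropy is $\H_{t+1}(a+1,b+1)$. On the
other hand, the $(a+1,b+1)$ entry of $A_t^{-1}$ is determined modulo one by the
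rest of its leading block. Hence
\begin{equation}\label{step}
\H_{t+1}(a+1,b+1)-\H_t(a+1,b+1)\ge G+G'-O(\ell),
\end{equation}
where $G=\H(Y\mid F,Y')-\eta$ and $G'=\H(Y'\mid F)-\eta'$.

\subsection*{The gain from a sum}
We describe the row case. Let $\omega$ denote the first $t$ rows and let
$\cS=(F,Y')$. Write $Y=\sum x_ic_i$, where the $c_i$ are the cut rows of
$A_t^{-1}$. The pairs $(x_i,c_i)$ with $i>a$ are exchangeable given $\cS$. By
exchangeability of the rows and the chain rule, the law of $x$ given $\omega$ has
average relative entropy at most $\kappa:=Cn\ell/\beta$ with respect to its
unbiased law.

The column case is the transpose, with $\cS=F$. There we write $h_\tau(\cdot)$ for
the differential entropy given $F$, after adding standard Gaussian noise
multiplied by $\tau$. In both cases $c_*$ denotes one of the exchangeable $c_i$.

\begin{lemma}\label{gain}
We have $\log D_t-\eta\le C\ell^2(G+C\delta)$, and likewise for $\eta'$ and $G'$.
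For every $\tau>0$, we have $G'\ge h_\tau(Y')-h_\tau(c_*)-O(\delta)$.
\end{lemma}

\begin{proof}
Take disjoint sets $I_0,I$ of $p$ exchangeable indices, with $*\in I$. Put
$Q=\sum_{i\notin I_0}x_ic_i$. In this proof, entropies of $Q$ and the $c_i$ are
conditioned on $\cS$ and $c_{I_0}$. Revealing $x_{I_0}$ shows that
$\H(Q)\le\eta+G+p$. Also
$$\H(c_*\mid Q)\ge\H(c_I\mid Q)/p\ge\eta-O(\delta).$$

By the chain rule and exchangeability, $x_*$ is on average within
$\sqrt{\kappa/p}$ in total variation of a fair bit, given $\omega$ and the other
$x_i$ with $i\notin I_0$. Replacing it by a fair bit changes our entropies by
$O(n^{0.75})$. Let $Q_0$ and $Q_1=Q_0+c_*$ be the values of $Q$ with $x_*$ set to
$0$ and $1$. Since $\H(c_*)\le\eta$, we get
\begin{equation}\label{indep}
\H(c_*)\ge\eta-O(\delta),\qquad\I(c_*;Q_i)=O(\delta)\quad(i=0,1).
\end{equation}
Thus $\H(Q_i)\ge\H(c_*\mid Q_{1-i})\ge\eta-O(\delta)$. The average of the two
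$\H(Q_i)$ is at most $\eta+G+O(\delta)$, so each is at most $\eta+2G+O(\delta)$.

Let $X,X'$ be conditionally independent copies of $Q_0$ given $c_*$. Both $(X,X')$
and $(X+c_*,X'+c_*)$ determine $X-X'$. By submodularity,
$$\H(X-X')\le2\H(Q_1)-\H(c_*\mid X,X')\le\eta+4G+O(\delta).$$
For independent variables write $\phi(U,V)=\H(U-V)-\H(U)$. Conditioning on $c_*$
as well, we have $\E\phi(X,X')\le4G+O(\delta)$.

The following consequences of submodularity are standard \cite{Tao,GGMT}:
\begin{gather*}
\phi(U,V+V')\le\phi(U,V)+\phi(U,V'),\qquad\phi(U,V')\le\phi(U,V)+\phi(V,V'),\\
\phi(2U,2V)\le\phi(U,V),\qquad\phi(X,2X')\le3\phi(X,X').
\end{gather*}
For the last, take a third copy $X''$ and write $X-2X'=(X-X'-X'')+(X''-X')$.
Together they give $\phi(X,2^iX')\le(3i+1)\phi(X,X')$.

The law of $X'$ is a mixture over $\omega$. By concavity, conditioning $X'$ on
$\omega$ does not increase the average of $\phi(X,2^iX')$. Let
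$\Sigma=\sum_{i<J}2^iQ_0^{(i)}$, where $J=C\ell$ and the copies are independent
given $\omega$. Then
$$\H(\Sigma\mid\omega)\le\E\big(\H(X)+\phi(X,\Sigma)\big)
\le\eta+CJ^2(G+C\delta).$$
On the other hand, apply the dilation trick of Section \ref{height} in the cokernel
of $A_t^T$, allowing for the bias and for the $u+p+1$ special coordinates. It gives
$$\H(\Sigma\mid\omega)\ge\E\log q_t-O(J(\kappa+u+p)).$$
This proves the first claim.

For the second, let a tilde denote the addition of noise. Reveal $c_{I_0}$ and
$x_{I_0}$, replace $x_*$ by a fair bit $i$, and condition on $Q_{1-i}$. What remains
of $Y'$ is a translate of $\pm c_*$. By \eqref{indep},
$$\H(Y'\mid\widetilde Y',F)\ge\H(c_*\mid\widetilde c_*,F)-O(\delta).$$
Now use $\H(U)=\H(U\mid\widetilde U)+h(\widetilde U)-h(\text{noise})$.
\end{proof}

For columns we need the gain with its exact constant. The next lemma provides it in
spite of the bias.

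\begin{lemma}\label{BL}
Let $X$ be a random $s\times a$ matrix of norm $n^{O(1)}$, and let
$\theta\in\{\pm1\}^s$. Suppose that the law of $\theta$ given $X$ has average
relative entropy at most $\kappa$ with respect to the uniform law, where
$1\le\kappa\le s\le a\le n$. Put $\epsilon=\sqrt{\kappa/s}$. Then for $\tau\le n$,
$$h_\tau(\theta^TX/\sqrt s\mid\theta)\ge h_\tau(X)/s
-O(\epsilon a\log(2n/\tau)+\kappa/\epsilon).$$
The same holds with everything conditioned on further data.
\end{lemma}

\begin{proof}
Let $X_w$ be $X$ plus Gaussian noise of variance $w$. Let $\psi$ be its score, and
let $\psi+\psi'$ be its score given $\theta$. By de Bruijn's identity,
$\frac d{dw}h(X_w)=\frac12\E|\psi|^2$ and $\frac12\int\E|\psi'|^2dw\le\kappa$.

The score is $-w^{-1/2}$ times a conditional expectation of a standard Gaussian
matrix. So $\E|\psi|^2\le sa/w$ and $\E\|\psi\|_{\rm op}^4\le Ca^2/w^2$. Apply the
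Hanson--Wright inequality \cite{HW} and the variational formula for relative
entropy, conditionally on $X_w$. This gives
$$\E|\theta^T\psi|^2\le\E|\psi|^2+C\sqrt{\kappa s}\,a/w .$$
The score of $\theta^TX_w/\sqrt s$ given $\theta$ is a conditional expectation of
$\theta^T(\psi+\psi')/\sqrt s$. Its Fisher information is therefore at most
$$\E|\psi|^2/s+C\epsilon a/w+(2/\epsilon)\E|\psi'|^2 .$$
Integrate from $w=\tau^2$ to $w=n^C$, where the two entropies in the lemma agree up
to $O(1)$.
\end{proof}

\begin{lemma}\label{sharp}
We have $G'\ge\frac a2\log\frac t4-O(\delta+\ell^4k^2/n)$. For laws supported on
$\mathcal G$, the term $\ell^4k^2/n$ can be omitted.
\end{lemma}

\begin{proof}
Split the exchangeable indices into $s_1=n^{0.4}$ blocks of size
$s_2=\lfloor(t-b)/s_1\rfloor$ and a remainder. Choose an independent sign
$\theta_l$ for each block, and put $\varepsilon_i=\theta_l(2y_i-1)$ on block $l$.
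Then
$$Y'=Y_0+\tfrac12\sum_l\theta_lX_l,\qquad
X_l=\sum_{i\in\text{block }l}\varepsilon_ic_i ,$$
where $Y_0$ depends only on $\omega$ and the $y_i$ outside the blocks.

Apply Lemma \ref{BL} to the $X_l$, conditionally on $Y_0$. Apply it again within
each block, conditionally on $Y_0$ and the other $X_l$. Removing this conditioning
costs $O(s_1n\ell/s_2)=O(\delta)$ per vector $c_i$. Since $s_2\le p$, the
dependence between the $c_i$ in a block also costs $O(\delta)$ per vector. As
$s_1s_2=t(1-O(n^{-0.15}))$, we obtain
\begin{equation}\label{epi}
h_{\tau\sqrt n}(Y')\ge h_\tau(c_*)+\tfrac a2\log\tfrac t4-O(\delta)
\qquad(e^{-n/k}\le\tau\le1).
\end{equation}
By Lemma \ref{gain}, it remains to bound either
$h_{\tau\sqrt n}(c_*)-h_\tau(c_*)$ or $h_{\tau\sqrt n}(Y')-h_\tau(Y')$, for a single
value of $\tau$.

The lattice containing $c_*$ has covolume $1/q_t$. Its dual is identified, with
polynomial distortion, with the integer left kernel of columns $a+1,\dots,t$. Let
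$M=cn/k$. By Lemma \ref{heights}(c), all but $\ell^3$ of its minima are at most
$e^{-M}$. Counting lattice points near the noisy observation gives
$$h_{e^{-M}}(c_*)\ge\eta'-\E\log q_t-O(k\ell),$$
while $h_1(c_*)\le O(k\ell)$. By pigeonholing and Lemma \ref{gain}, some $\tau$
satisfies
$$h_{\tau\sqrt n}(c_*)-h_\tau(c_*)\le C\ell^3(G'+C\delta+k)/M .$$
Substituting and solving for $G'$ proves the first claim.

On $\mathcal G$, take $\tau=n^{-C_1}$ with $C_1$ large, and condition on $\omega$.
Let $\varphi$ be the density that $Y'$ plus noise would have if $y$ were uniform.
The left kernel is unstructured, so $|\widehat\varphi(\xi)|$ is at most $e^{-cn}$
times the Gaussian factor for $\Omega\le|\xi|_\infty\le n/\tau$. Here
$\Omega=n^{O(1)}$ does not depend on $C_1$.

Cut off $\widehat\varphi$ smoothly in each coordinate, between $\Omega$ and
$2\Omega$, to obtain $\varphi_0$. The difference $\varphi-\varphi_0$ is at most
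$e^{-cn}$, and also at most $n^{O(a)}\prod(1+z_i^2)^{-1}$. It is therefore at most
$e^{-c'n}\prod(1+z_i^2)^{-2/3}$. By Taylor's formula and Bernstein's inequality in
$L^1$, the function
$$z\mapsto\sup_{z'}|\varphi_0(z+z')|\,e^{-n^2\Omega|z'|_1}$$
has integral $O(1)$. So $\varphi$ has a majorant $\varphi^*$ of integral $O(1)$ whose
logarithm is $n^3\Omega$-Lipschitz.

Let $E=-\E\log\varphi^*(\widetilde Y')$. Then $h_\tau(Y'\mid\omega)\ge E-\kappa$,
while Gibbs' inequality gives $h_{\tau\sqrt n}(Y'\mid\omega)\le E+O(1)$. The
difference $h_{\tau\sqrt n}-h_\tau$ is a mutual information with independent noise,
so it does not increase when $\omega$ is replaced by $F$. It is thus $O(\kappa)$.
\end{proof}

\subsection*{Conclusion}
Let $\Phi_t$ be the average over $a,b$ of $a\log D_t-\H_t(a+1,b+1)$. Since
$\H_t(a,b)\ge(a-u)\eta$, the average of $\log D_t-\eta$ is at least
$\Phi_t/k-O(n^{0.9})$. Also $\log(D_{t+1}/D_t)=\frac12\log\frac{t+1}4$. So
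\eqref{step} and Lemmas \ref{gain} and \ref{sharp} give
$$\Phi_{t+1}\le\Big(1-\frac c{k\ell^2}\Big)\Phi_t+O(d_0),$$
where $d_0=\ell^4k^2/n$ in general and $d_0=n^{0.9}$ on $\mathcal G$. Iterating from
$t=n/2$, we find $\Phi_t=O(k\ell^2d_0)$ at $t=n-\beta$. Hence for some $a,b$,
\begin{equation}\label{Fbig}
\H(F)\ge k\,\E\log q_t-O(k\ell^2d_0).
\end{equation}

It remains to pass from $F$ to $V$. Let $\Lambda$ be the projection of $\Z^{n+u}$ to
the kernel of rows $b+1,\dots,t$ of the bordered matrix. It has rank $O(\beta)$ and
covolume at least $n^{-O(\beta)}/q_t$. Multiplication by $V$, extended by zero on the
border, maps $\Lambda$ onto $\Z^r$.

Record the Gram matrix of a reduced basis of $\Lambda^*$. In the corresponding
coordinates, record this map, the first $b$ rows, and the unit vectors with indices
in $[1,u]$, $(u+k,a]$ and $(t,n+u]$. These data have entropy $O(\beta n\ell)$. With
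the images in $\Lambda$ of the unit vectors $u+1,\dots,u+k$, they determine $F$.

Each of these $k$ images lies in the unit ball, and in the fibre over a row of $V$.
The kernel of $\Lambda\to\Z^r$ is spanned by vectors of polynomial length and has
covolume $N\covol\Lambda$. So a fibre has at most $n^{O(\beta)}q_t/N$ points in the
ball. Therefore the first $k$ rows of $V$ have entropy at least
$$\H(F)-k\,\E\log(q_t/N)-O(\beta n\ell).$$
With \eqref{Fbig}, this proves the proposition. \qed

\section{Kloosterman-type arguments}\label{kloos}

We now prove Lemma \ref{minor}. In this section $X\preceq Y$ means
$X\le R^{O(1/\nu)}Y$. Condition on the first $\nu-2$ columns of $Z$, which we may
assume have length at most $nT$. They are dependent with probability $O(T^{-3})$,
and this case is negligible because $|f(0)|\le R^{12}/D$.

Otherwise, let $\mathcal M^*$ be the rank two lattice of integer vectors orthogonal
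to them. Let $v=\epsilon T^{\nu-2}$ be its covolume and $\lambda$ its first minimum.
There are $\lesssim v^\nu$ lattices with covolume about $v$. For each one that can
occur, a column is orthogonal to it with probability $\lesssim1/(T^2v)$. Hence
\begin{equation}\label{eps}
\P(\epsilon\le s)\lesssim s^2 .
\end{equation}
If $\epsilon\ge D^{-0.001}$ and $w\in\mathcal M^*$ is primitive with
$|w|\le D^{0.499}$, then $w^\perp\cap\Z^\nu$ has all minima at most $n^2T$. A column
lies in such a hyperplane with probability $\lesssim1/(T|w|)$. Summing over $w$,
this event has probability at most $D^{-0.001}$.

The last two columns project to vectors $y_1,y_2$ in the dual lattice $\mathcal M$.
We have $g\det Z=G[y_1,y_2]$, where $[\cdot,\cdot]$ is the determinant in a basis of
$\mathcal M$ and $G$ is an integer with $1\le|G|\preceq1/\epsilon$. By Lemma
\ref{pack}, this equals $m$ with conditional probability $\lesssim1/(\epsilon D)$.
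By \eqref{eps} and H\"older's inequality, we may therefore assume
$\epsilon\ge D^{-0.001}$ and $\lambda\ge D^{0.499}$, at a cost of $O(D^{-1-c})$.

The fibres of the projection are cosets of a lattice with minima at most $nT$.
Poisson summation along them turns the twisted Gaussian weight of each column into
$(T^2v)^{-1}e^{-\pi|y|^2/T^2}$ times a combination of characters of total mass
$\lesssim1$. So it is enough to estimate
$$\int_0^1S(\alpha)e(-\alpha m)\Big(1-\sum_{a/q:\,q\le R}
e^{-\pi\sigma^2(\alpha-a/q)^2}\Big)d\alpha,$$
where, for an arbitrary $\xi$,
$$S(\alpha)=(T^2v)^{-2}\sum_{y\in\mathcal M^2}e^{-\pi|y|^2/T^2}
e(\alpha G[y_1,y_2]+\xi\cdot y).$$

Put $A=|G|T^2v$, so that $\epsilon D\le A\preceq D$. Write $G/q=G'/q'$ in lowest
terms. For $(a,q)=1$, Poisson summation gives
$$S(a/q+\beta)=q'^{-2}\sum_{w\in(\mathcal M^*)^2}
e\big(\pm\overline{aG'}[w_1,w_2]/q'\big)\,\Theta(\xi-w/q',\beta),$$
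$$|\Theta(\zeta,\beta)|=\frac1{1+\beta^2A^2}
\exp\Big(-\frac{\pi T^2|\zeta|^2}{1+\beta^2A^2}\Big).$$
Thus
$$\sum_w|\Theta|\le C(1+|\beta|A)^{-2}+C(q/\lambda)^4(1+|\beta|A)^2.$$

Use the Farey dissection of order $Q=\sqrt D$. For fixed $q$ and
$|\beta|\le1/(qQ)$, the $a$ whose arc contains $a/q+\beta$ are those with $\bar a$
in an interval modulo $q$. By completion and Weil's bound
\cite[Chapters 11 and 20]{IK}, the sum over these $a$ is
$O(q^{0.55}(q,m)^{1/2})$. A denominator $q>R$ therefore contributes
$$\preceq\frac{(q,G)^2(q,m)^{1/2}}{q^{1.45}}\Big(\frac1A+\frac qQD^{-0.996}\Big).$$
For the first term, use $(q,G)^2\le|G|^{7/4}q^{1/4}$ and \eqref{tail}. Its sum over
$q$ is $\preceq\epsilon^{-7/4}R^{-0.1}/D$. The second term sums to $O(D^{-1.1})$.

On the arcs with $q\le R$ the last factor in the integral is
$O(\min(1,\sigma^2\beta^2))$, up to negligible tails. Estimating the sum over $a$
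trivially, these arcs contribute
$$O(R^2\sigma^{1/2}A^{-3/2}+D^{-1.1})\preceq\epsilon^{-3/2}R^{-3}/D.$$
Finally $\E\epsilon^{-7/4}\lesssim1$ by \eqref{eps}, and the lemma follows. \qed

\section{Hal\'asz-type arguments}\label{hal}

We now prove Lemma \ref{halasz}. Let $A$ be $B'$ or its transpose, with $s$ rows
and $t$ columns. We first show that, with probability $1-e^{-cn}$,
\begin{equation}\label{torsion}
\|\theta\|\ge c_0\sqrt n\quad\text{whenever }\theta\ne0\text{ has order at most }R
\text{ and }A\theta=0 .
\end{equation}

\emph{Dyadic multiples.} Let $J=10\ell$. We claim that, with probability
$1-e^{-cn}$, every such $\theta$ satisfies
\begin{equation}\label{escape}
\max_{0\le i\le J}\|2^i\theta\|>\sqrt n/\ell^2 .
\end{equation}
If \eqref{escape} fails, all but $O(n/\ell^3)$ coordinates of $\theta$ are within
$2^{-J}$ of zero. Set those to zero and round the others to multiples of $2^{-J}$.
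There are $e^{o(n)}$ possible results $\theta'$, and every row $x$ satisfies
$\|x\cdot\theta'\|\le n2^{-J}$. If a coordinate of $\theta'$ is further than
$2n2^{-J}$ from zero, this has probability at most $2^{-s}$. Otherwise $\theta$ has
a real representative so small that it lies in the kernel. A multiple of it is then
a non-zero integer kernel vector of length at most $R$, contrary to Lemma
\ref{LCD}.

\emph{Level sets.} Let $\Theta\subset(\R/\Z)^t$ be a subgroup of order $q\le R$
whose non-zero elements satisfy \eqref{escape}. Put
$\Theta_a=\{\theta\in\Theta:\|\theta\|\le a\}$. Let $M$ be a large constant, and
suppose that $|\Theta_a|\ge2$ and $5Ma\le\sqrt n/\ell^2$.

The set $\Theta_{4a}$ is covered by $P=|\Theta_{5a}|/|\Theta_a|$ translates of
$\Theta_{2a}$. So the dilate of $\Theta_a$ by $2^i$ is covered by $P^i$ translates.
By \eqref{escape}, two distinct elements cannot share a translate for every
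$i\le J$. Hence $|\Theta_a|\le P^{J^2}$.

Again by \eqref{escape}, the $M$-fold sumset of $\Theta_{5a}$ is not a subgroup. It
therefore contains $M/4$ disjoint translates of $\Theta_{5a}$, centred along a
geodesic in the Cayley graph. Thus
\begin{equation}\label{growth}
|\Theta_{5Ma}|\ge\tfrac M4|\Theta_a|^{1+1/J^2}.
\end{equation}

\emph{Lazy rows.} A random row annihilates $\Theta$ with probability at most
$\lambda/q$, where $\lambda=\sum_\Theta e^{-c\|\theta\|^2}$. Consider instead a row
with independent symmetric entries in $\{0,\pm1\}$, each non-zero with a small
constant probability $\mu$. It annihilates $\Theta$ with probability at least
$\lambda'/q$, where $\lambda'=\sum_\Theta e^{-c\|\theta\|^2/(5M)^2}$. Integrate
\eqref{growth} over the levels and use Jensen's inequality. For large $M$, this
shows that $\lambda\ge1.2$ implies $\lambda'\ge2\lambda^{1+1/J^2}$.

Let $s'=s-C\log R$, with $C$ large in terms of $\mu$. Each of $s'$ lazy rows falls
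in the span of its predecessors, modulo some prime dividing $q$, with probability
at most $R^{-2}$. Each such row multiplies our bound for the number of subgroups by
$q$. So the expected number of subgroups of order $q$ annihilated by these rows is
$O(q^{t-s'})$. Since $(1+1/J^2)s'\ge s$,
$$\sum_{\Theta:\,\lambda\ge1.2}(\lambda/q)^s\le2^{-s'}q^{s'-s}
\sum_\Theta(\lambda'/q)^{s'}=O(2^{-s'}R^\nu).$$

If $c_0$ is small, at most $(0.6q_1)^t$ elements of a given order $q_1\ge2$ have
$\|\theta\|<c_0\sqrt n$. So $O(R(0.6q)^t)$ subgroups of order $q$ contain such an
element. Those with $\lambda<1.2$ contribute at most $0.72^nR^{O(\nu)}$. Summing
over $q$ proves \eqref{torsion}.

If $g=a$, the columns of $B'$ annihilate a subgroup of order $a$ in
$(\R/\Z)^{n-\nu}$. There are $O(a^{n-\nu})$ such subgroups, and those allowed by
\eqref{torsion} have $\lambda\le1+e^{-cn}$. This gives the bound $O(a^{-\nu})$.

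\emph{Real shifts.} Assume \eqref{torsion}, that $\ker B'$ is unstructured, and
that $B'-\E B'$ has norm $O(\sqrt n)$. Let $\alpha=c_1\sqrt n$ with $c_1$ small.
Suppose $\|\theta+v\|\le\alpha$, where $\theta$ has order $q$. Among the non-zero
multiples $\theta_1$ of $\theta$ and the kernel vectors $v$ with
$\|\theta_1+v\|\le\alpha$, choose a pair with $|v|$ minimal. Then
$c_0\sqrt n/2\le|v|\le R^{11}$.

Take $w\in\Z^n-\theta_1$ within $\alpha$ of $v$. For $|\tau|\le1/2$, minimality gives
$\|\theta_2+\tau w\|\ge\alpha/2$ for every non-zero multiple $\theta_2$ of $\theta$.
Also $\|\tau w\|\ge c\min(|\tau v|,\sqrt n)-1$. For a fixed $w$ with these two
properties, Fourier inversion gives
$$\E\,1_{x\cdot\theta=0}\,e^{-(x\cdot w-z)^2/\alpha^2}\le C\alpha/(q|v|)$$
for every $z$, with $C$ independent of $c_1$.

The rows $x_i$ of $B'$ satisfy $\sum(x_i\cdot w-z)^2\le Cn\alpha^2$ for some integer
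$|z|\le n$. For given $q$ and dyadic $|v|$, there are at most
$q^{n+1}(C|v|/\sqrt n)^n$ choices of $\theta,w,z$. The total probability is
therefore at most $(Cc_1)^nR^{O(\nu)}$. This proves \eqref{far}. \qed

\section{The singular integral}\label{integral}

We work with $M_{n+1}$. Let $d_j$ be the distance from a row to the span of the
preceding rows, when that span has codimension $j$. Put $v=\prod_{j\ge2}d_j$.

\begin{proof}[Proof of Lemma \ref{arch}]
If the kernel of the preceding rows is unstructured, Fourier inversion gives
$\P(d_j\le\epsilon)\le(C\epsilon)^j$ for $e^{-cn/j}\le\epsilon\le1$. So, outside
probability $e^{-cn}$, all kernels with $j\le cn$ are unstructured and
$d_j\ge e^{-cn/j}$ for all $j\ge2$. We restrict to these events step by step. This
is harmless, because $K\le R^{10}/D$.

Conditionally on the preceding rows, $d_j^2$ has mean $j$. The small ball bound,
the concentration of $d_j$ and Taylor's formula show that
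$\E(d_j/\sqrt j)^{-3/2}\le1+C/j$ for $j\ge2$. Hence
\begin{equation}\label{negative}
\E\,v^{-3/2}\le n^C(n!)^{-3/4}.
\end{equation}

Given the first $n$ rows, the characteristic function of $\det M_{n+1}/v$ is
$O(e^{-c\min(\xi^2,n)})$ for $|\xi|\le e^{cn}$. By Lemma \ref{heights}(a), this
covers the frequencies that matter for smoothing at the scales $2^n\sigma$ and
$2^n\sigma_0$. Up to exponentially small errors, the smoothed conditional density of
$\det M_{n+1}$ is therefore $O(1/v)$. Moving the point of evaluation or the smoothing
scale by $s$ changes it by $O(s^{1/2}v^{-3/2})$. Both claims now follow from
\eqref{negative} and H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
The preceding proof shows that
$$\rho_n(m)=\rho_n(0)+O\big((n^C(|m|/D)^{1/2}+e^{-cn})/D\big).$$
By Theorem \ref{main}, it suffices to evaluate $\rho_n(0)$.

Let $(p_{il})$ be the orthogonal projection onto the kernel of the first $n+1-j$
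rows. We claim that with probability $1-n^{-\omega(1)}$,
\begin{equation}\label{diag}
p_{ii}=(1+o(1))j/n\qquad\text{for all }i\text{ and all }j\ge n^{0.001}.
\end{equation}
Indeed $1/p_{ii}=1+y^TG_iy$, where $y$ is column $i$ and $G_i$ is the inverse Gram
matrix of the rows with that column removed. By \cite[Theorem 1.1]{RV}, those rows
have least singular value at least $cj/\sqrt n$ with probability $1-e^{-cj}$. So
$G_i$ has norm $O(n/j^2)$. Its trace is a sum of inverse squared distances, so
$1+\operatorname{tr}G_i\ge cn/j$. The Hanson--Wright inequality gives
$1/p_{ii}=(1+o(1))(1+\operatorname{tr}G_i)$. By interlacing, the traces for different
$i$ differ by $O(n/j^2)$. Since $\sum p_{ii}=j$, the claim follows.

Let $\chi_j$ be the length of a standard Gaussian vector in $\R^j$. The conditional
variance of $d_j^2$ is $2(j-\sum p_{ii}^2)$. So for $j\ge n^{0.001}$, Taylor's formula
gives
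$$\E(d_j^{-1}\mid\text{preceding rows})=\E\chi_j^{-1}\cdot
\exp\Big(-\frac3{4j^2}\sum_ip_{ii}^2+O(j^{-3/2})\Big).$$
By \eqref{diag}, the product of the exponential factors is $e^{-3/4}+o(1)$.

For $2\le j<n^{0.001}$ we have $p_{ii}\le2n^{-0.999}$. Apply Lindeberg's replacement
to $(|z|^2+n^{-0.2})^{-1/2}$, and remove the regularization with the negative moment
bound above. This gives the conditional expectation $\E\chi_j^{-1}+O(n^{-0.04})$.

For the last row, the central limit theorem and our bound on the characteristic
function give smoothed density $(1+o(1))/(\sqrt{2\pi}\,v)$ at zero, provided
$v\ge n2^n\sigma_0$. By \eqref{negative}, that condition fails with probability
$n^{-\omega(1)}$, and events of such probability remain negligible under the weight
$1/v$. So the smoothed density of $\det M_{n+1}$ at zero is asymptotic to
$$\frac{e^{-3/4}}{\sqrt{2\pi}}\prod_{j=2}^{n+1}
\frac{\Gamma(\frac{j-1}2)}{\sqrt2\,\Gamma(\frac j2)}
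=\frac{e^{-3/4}\,2^{-(n+1)/2}}{\Gamma(\frac{n+1}2)}.$$
Multiplying by $2^n$ gives $\rho_n(0)$, and the theorem follows.
\end{proof}

\end{document}
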